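\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\off}{\text{ off }}

\title{Percolation with a defect plane at bulk criticality:\\
failure of the Newman--Wu conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider bond percolation on $\Z^d$ with density $\sigma$ on an $s$-dimensional
sublattice and density $p$ on all other edges. Let $\sigma^*(p)$ be the threshold
in $\sigma$, and let $p_c$ be the bulk critical density. Newman and Wu conjectured
in 1997 that $\sigma^*(p_c)>p_c$ whenever $2\le s<d$, and proved this for large $d$
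and $s\le d-3$. We show that for every $d\ge 11$ the conjecture is false in both
remaining cases: if $s=d-1$ or $s=d-2$, then an arbitrarily weak enhancement of
the defect makes the critical lattice percolate. We also find the exact asymptotic
form of the critical curve. As $p\uparrow p_c$, the difference $\sigma^*(p)-p_c$ is
asymptotic to $K_1\sqrt{p_c-p}$ if $s=d-1$, and to $K_2/|\log(p_c-p)|$ if $s=d-2$,
where $K_1$ and $K_2$ are explicit in terms of one bulk amplitude. At $p=p_c$ and
$\sigma=p_c+\eps$, the percolation probability is of order $\eps^2$ in the first
case and equals $\exp(-(K_2+o(1))/\eps)$ in the second.
\end{abstract}

\section{Introduction}

A flat defect in a random medium may carry an infinite cluster when the medium
around it does not. The simplest model of this surface transition is bond
percolation on $\Z^d$ with one density on a sublattice $\Z^s$ and another in the
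bulk \cite{MSS,NW,Z}. Iliev, Janse van Rensburg and Madras \cite{IJM} described its
phase diagram and proved that the transition is sharp. Uniqueness of the infinite
cluster and approximation by slabs were studied in reference \cite{LMSV}, and the
effect of a defect line on subcritical correlations in reference \cite{FIV}.

The basic question about the model concerns a bulk which is exactly critical: can
the defect then be strengthened at all without creating an infinite cluster? For a
line in the square lattice it can, by a theorem of Zhang \cite{Z}. Newman and Wu
\cite{NW} conjectured that it can for all $2\le s<d$, and proved this for large $d$
and $s\le d-3$. As noted in reference \cite{IJM}, their conjecture implies that
homogeneous critical percolation has no infinite cluster. That consequence has
recently been established in all dimensions (see the accounts in references
\cite{BR,Gou}).

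In this paper we decide the conjecture for every $d\ge11$ and every $s$. It fails
precisely when the defect has codimension one or two. In these cases we determine
the critical curve to leading order, including the constant, and we find how the
percolation probability vanishes with the strength of the defect.

There is an old heuristic for such a result. In the scaling theory of defect planes
\cite{BM,BE}, a weak defect is relevant if $(d-s)\nu<1$, where $\nu$ is the
correlation length exponent. In high dimensions $\nu=\frac12$, so codimension one
should be relevant, while codimension two is marginal. The linear version of the
problem is the binding of a particle by a weak potential in one or two dimensions
\cite{Si}. For percolation, the BK inequality compares the model to a linear one
only in the direction which rules out an infinite cluster, and it loses a constant
factor. Our task is to make this comparison in both directions, and without loss.

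\subsection{Homogeneous percolation}
\label{sec-hom}

Let $\LL$ be the nearest neighbour lattice on $\Z^d$, with basis $e_1,\dots,e_d$.
We write $|x|$ for the maximum norm and $\|x\|$ for the Euclidean norm. Put
$B(n)=\{x:|x|\le n\}$, $B_y(n)=y+B(n)$ and $\partial B(n)=\{x:|x|=n\}$.

Let $P_p$ be bond percolation at density $p$, with expectation $E_p$ and critical
density $p_c=p_c(d)$. The cluster at the origin, regarded as a set of vertices, is
$C$. Let $\tau_p(x)=P_p(0\lr x)$ and $\chi(p)=\sum_x\tau_p(x)$. We write
``$y\lr z\off S$'' if $y$ and $z$ are joined by an open path with no vertex in $S$.
This event has probability $\tau^S_p(y,z)$, and $C^S(y)$ is the set of $z$ for which
it occurs. In particular $C^S(y)$ is empty if $y\in S$. For the FKG and BK
inequalities and Russo's formula see reference \cite{G}.

The notation $f\lesssim f'$ means that $f$ is at most a constant multiple of $f'$.
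Unless stated otherwise, the constant depends only on $d$. We write $f\asymp f'$ if
this holds in both directions, and $f\sim f'$ if $f/f'\to1$. Define
\[
\xi=(p_c-p)^{-1/2},\qquad g(x)=(1+|x|)^{2-d},\qquad g_2(x)=(1+|x|)^{4-d}.
\]
Throughout the paper we assume that $d>6$ and that the following holds.
\begin{itemize}
\item[(H1)] There is a $K_0>0$ such that $\tau_{p_c}(x)\sim K_0\|x\|^{2-d}$ as
$|x|\to\infty$. Moreover
$\hat\tau_p(k)=\sum_x\tau_p(x)\exp(ik\cdot x)\lesssim\|k\|^{-2}$ for $p<p_c$ and
$k\in[-\pi,\pi]^d$.
\end{itemize}
This is a theorem for all $d\ge11$, due to Fitzner and van der Hofstad
\cite[Theorems 1.1 and 1.4]{FH}, building on references \cite{H,HS}. Our results are
therefore unconditional for $d\ge11$. We shall use three known consequences of (H1).
\begin{itemize}
\item[(H2)] There are $c,c'>0$ such that, for all $x$ and all $p<p_c$ close to $p_c$,
\[
g(x)\exp(-c'|x|/\xi)\;\lesssim\;\tau_p(x)\;\lesssim\; g(x)\exp(-c|x|/\xi).
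\]
The upper bound is due to Hutchcroft, Michta and Slade \cite{HMS}, and the lower
bound to Panis and Schapira \cite{PS}. In particular $\chi(p)\asymp\xi^2$.
\item[(H3)] We have $\pi_n:=P_{p_c}(0\lr\partial B(n))\lesssim n^{-2}$ \cite{KN}, and
$\sum_{u\in\partial B(n)}P_{p_c}(0\lr u\text{ in }B(n))\lesssim1$ \cite{HMS,PS}.
In particular all clusters are finite at $p_c$.
\item[(H4)] There is a probability measure $P_\infty$, the \emph{incipient infinite
cluster}, such that for every cylinder event $\mathcal E$,
\[
\lim_{R\to\infty}\ \sup_{V,D}\
\bigl|P_{p_c}(\mathcal E\mid 0\lr V\off D)-P_\infty(\mathcal E)\bigr|=0 .
\]
The supremum is over sets of vertices $V$ and $D$, disjoint from $B(R)$, for which
the conditioning is possible. This is the main theorem of Chatterjee, Chinmay,
Hanson and Sosoe \cite{CCHS1}. We write $E_\infty$ for the expectation.
\end{itemize}

We also record some elementary bounds. One has $g*g\lesssim g_2$ and
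\begin{equation}
g(u-y)\,g(z-u)\;\lesssim\; g(z-y)\,[\,g(u-y)+g(u-z)\,].
\label{eq-gg}
\end{equation}
Hence the tree-graph inequality \cite{AN} gives, for $p\le p_c$,
\begin{equation}
P_p(y\lr z,\ y\lr u)\le\sum_{x}\tau_p(x-y)\tau_p(z-x)\tau_p(u-x)
\lesssim g(z-y)\,[\,g_2(u-y)+g_2(u-z)\,].
\label{eq-tree}
\end{equation}
Finally, for fixed exponents with $0<\alpha<j<\alpha+\alpha'$, uniformly in
$x\in\Z^j$ and $m\ge1$,
\begin{equation}
\sum_{u\in\Z^j}(1+|u-x|)^{-\alpha}(m+|u|)^{-\alpha'}\;\lesssim\;m^{j-\alpha-\alpha'} .
\label{eq-conv}
\end{equation}
(Replacing both distances by the smaller one reduces this to the case $x=0$.)

\subsection{Inhomogeneous percolation}

Let $2\le s<d$. The defect plane is $\LL_0=\Z^s\times\{0\}^{d-s}$. Under
$P^I_{p,\sigma}$ the edges are independent, with density $\sigma$ in $\LL_0$ and
density $p$ elsewhere. As in reference \cite{IJM}, put
\[
\theta^I(p,\sigma)=P^I_{p,\sigma}(0\lr\infty),\qquad
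\sigma^*(p)=\inf\{\sigma:\theta^I(p,\sigma)>0\}.
\]
The function $\sigma^*$ is non-increasing. It is at least $p_c$ for $p<p_c$, and it
vanishes for $p>p_c$ \cite{IJM}. For $p<p_c$ its graph separates the subcritical
region from the surface supercritical region. The Newman--Wu conjecture states that
$p_c(d)<\sigma^*(p_c(d))<p_c(s)$. The second inequality was proved in reference
\cite{IJM}, and we are concerned with the first.

Our results involve one constant of the homogeneous model. The susceptibility
satisfies $\chi(p)\sim\Gamma/(p_c-p)$ for some $\Gamma>0$ (see proposition
\ref{prop-bulk}). Let $\Omega_d$ be the area of the unit sphere in $\R^d$, and put
\begin{equation}
\xi_0^2=\frac{\Gamma}{(d-2)\,\Omega_d\,K_0},\qquad
K_1=\frac{2d}{d-1}\,\xi_0,\qquad K_2=\frac{4\pi d}{d-2}\,\xi_0^2 .
\label{eq-const}
\end{equation}
The number $\xi_0$ is the amplitude of the bulk correlation length, in the sense of
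equation \eqref{eq-OZ} below.

In section \ref{sec-boundary} we state our main result, theorem \ref{thm-curve}. It
says that $\sigma^*(p_c)=p_c$ if and only if $d-s\le2$, and that as $p\uparrow p_c$,
\[
\sigma^*(p)-p_c\sim K_1\sqrt{p_c-p}\quad(s=d-1),\qquad
\sigma^*(p)-p_c\sim \frac{K_2}{|\log(p_c-p)|}\quad(s=d-2).
\]
In these two cases the three phases of the model meet at the homogeneous critical
point $(p_c,p_c)$.

The proof regards the extra open edges of $\LL_0$ as links between bulk clusters.
In section \ref{sec-ends} we show that the two ends of a long bulk connection are
asymptotically independent. As a result, the mutual avoidance of consecutive
clusters in a chain costs one constant factor per link. Section \ref{sec-sub} uses
this to bound $\sigma^*$ from below. The matching upper bound, which is the main
part of the work, is proved in section \ref{sec-super}.

In section \ref{sec-theta} we take $p=p_c$ and estimate $\theta^I(p_c,p_c+\eps)$
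(theorem \ref{thm-theta}). Section \ref{sec-conc} discusses what remains open.
The asymptotics that we need for the homogeneous model are derived in the appendix.

\section{The phase boundary}
\label{sec-boundary}

The mean number of vertices of $\LL_0$ in the homogeneous cluster at the origin is
\[
G(p)=\sum_{z\in\LL_0}\tau_p(z).
\]

\begin{theorem}
\label{thm-curve}
Let $d\ge11$, or more generally let $d>6$ and assume \emph{(H1)}. Let $2\le s<d$. Then
\[
\sigma^*(p_c)=p_c\quad\text{if and only if}\quad s\in\{d-1,d-2\}.
\]
In these two cases, as $p\uparrow p_c$,
\[
\sigma^*(p)-p_c\;\sim\;\frac{d\,\Gamma}{s\,G(p)}\;\sim\;
\begin{cases}
K_1\sqrt{p_c-p}&\text{if }s=d-1,\\[1mm]
K_2/|\log(p_c-p)|&\text{if }s=d-2.
\end{cases}
\]
\end{theorem}

For $p\le p_c$ and $\sigma\ge p$ we construct the model as follows. Let $\omega$ have
law $P_p$. Let $\zeta$ be an independent percolation on the edges of $\LL_0$, with
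density $t$ given by
\[
\sigma=p+(1-p)t .
\]
The union of $\omega$ and $\zeta$ has law $P^I_{p,\sigma}$. Except in the appendix,
sums over $e$ run over the $2s$ vectors $\pm e_1,\dots,\pm e_s$.

The $\omega$-cluster $U$ of a vertex $y$ is finite. An infinite self-avoiding open
path from $y$ therefore leaves $U$ for the last time along a $\zeta$-open edge from
some $z\in U\cap\LL_0$ to $z+e$, and then goes to infinity off $U$. Given $U$, the
configuration $\zeta$ and the edges not touching $U$ have their original law. Hence
\begin{equation}
P^I_{p,\sigma}(y\lr\infty)\;\le\;2st\,\theta^I(p,\sigma)\sum_{z\in\LL_0}\tau_p(z-y).
\label{eq-crude}
\end{equation}
If $s\le d-3$, then $G(p_c)<\infty$ by (H1). Taking $y=0$ and $t$ small then gives
$\sigma^*(p_c)>p_c$, which is the result of Newman and Wu.

\emph{From now on $s\in\{d-1,d-2\}$.} By (H2), for $p<p_c$ close to $p_c$,
\begin{equation}
G(p)\asymp\begin{cases}\xi&\text{if }s=d-1,\\ \log\xi&\text{if }s=d-2,\end{cases}
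\qquad\text{and}\qquad
\sup_{y\in\Z^d}\sum_{z\in\LL_0}\tau_p(z-y)\lesssim G(p).
\label{eq-G}
\end{equation}

Equation \eqref{eq-crude} ignores the fact that the path from $z+e$ must avoid $U$.
To measure this effect, define for a finite set $A$ and a unit vector $e$
\[
W(A)=P_\infty\bigl(C^A(0)\text{ is infinite}\bigr),\qquad
\Xi_r^e=(C-e)\cap B(r),\qquad \rho_r=E_\infty W(\Xi^e_r).
\]
The function $W$ is non-increasing, with $W(\emptyset)=1$, and $W(A)=0$ if $0\in A$.
By symmetry $\rho_r$ does not depend on $e$. It decreases to a limit $\rho$ as
$r\to\infty$. This limit is the probability that an incipient infinite cluster
reaches infinity off an independent one rooted at a neighbouring vertex.

\begin{proposition}
\label{prop-bulk}
We have $\rho>0$. As $p\uparrow p_c$, we have $\chi(p)\sim\Gamma/(p_c-p)$ with
$\Gamma=(1-p_c)/(2d\rho)$, and
\[
G(p)\sim\frac{\Gamma}{2\xi_0}\,\xi\quad(s=d-1),\qquad
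G(p)\sim\frac{\Gamma}{2\pi\xi_0^2}\,\log\xi\quad(s=d-2).
\]
\end{proposition}

This is proved in the appendix. The next two propositions say that the transition
occurs when $2s\rho\,t\,G(p)$ passes through $1$. For $L\le\infty$ let
$G_L(p)=\sum_{z\in\LL_0\cap B(L)}\tau_p(z)$, and put $\pi_\infty=0$.

\begin{proposition}
\label{prop-sub}
Let $0<\lambda<1$. There are $p_0<p_c$ and $L_0,K<\infty$ with the following property.
If $p_0\le p\le p_c$, $L_0\le L\le\infty$ and $2s\rho\,t\,G_L(p)\le\lambda$, then
$\theta^I(p,\sigma)\le K\pi_L$.
\end{proposition}

\begin{proposition}
\label{prop-super}
Let $\lambda>1$. If $p<p_c$ is close enough to $p_c$ and $2s\rho\,t\,G(p)=\lambda$, then
$\theta^I(p,\sigma)>0$.
\end{proposition}

\begin{proof}[Proof of theorem \ref{thm-curve}]
Proposition \ref{prop-sub} with $L=\infty$ and proposition \ref{prop-super} give
\[
\sigma^*(p)-p\;\sim\;\frac{1-p_c}{2s\rho\,G(p)}\;=\;\frac{d\,\Gamma}{s\,G(p)}.
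\]
Since $p_c-p=o(1/G(p))$, the same holds for $\sigma^*(p)-p_c$. The explicit forms
follow from proposition \ref{prop-bulk}. By monotonicity,
$\sigma^*(p_c)\le\lim_{p\uparrow p_c}\sigma^*(p)=p_c$. The reverse inequality holds
because $\theta^I(p_c,p_c)=0$.
\end{proof}

\section{The two ends of a long connection}
\label{sec-ends}

Property (H4) is used in reference \cite{CCHS2} to decouple distant parts of a
critical connection. We need a statement of this kind which also holds slightly
below $p_c$.

\begin{lemma}
\label{lem-ends}
Fix $r$ and a unit vector $e$. Let $A\subseteq B(r)$, and let $F$ be a function from
the subsets of $B(r)$ to $[0,1]$. Then
\[
E_p\Bigl[\one\{z\in C^A(0)\}\,F\bigl((C^A(0)-z-e)\cap B(r)\bigr)\Bigr]
=\bigl(W(A)\,E_\infty F(\Xi^e_r)+o(1)\bigr)\,\tau_p(z).
\]
Here $o(1)\to0$, uniformly in $A$ and $F$, as $|z|\to\infty$ and $p\to p_c$ with
$p\le p_c$, at any relative rate.
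\end{lemma}

\begin{proof}
Uniformity is automatic, since $B(r)$ has finitely many subsets. We shall use the
bound $\tau_p(z-u)\le p^{-d|u|}\tau_p(z)$, which follows from the FKG inequality.

\smallskip\noindent\emph{Step 1.} We show that for a cylinder event $\mathcal E$,
\begin{equation}
P_p(\mathcal E,\ 0\lr z\off S)=\bigl(P_\infty(\mathcal E)+o(1)\bigr)\,\tau_p^S(0,z)
\label{eq-step1}
\end{equation}
as $p\to p_c$ and the distance from $0$ to $S\cup\{z\}$ tends to infinity.

Let $\eta>0$. By (H4) we can choose $R$ so that $\mathcal E$ depends only on edges
in $B(R)$ and
\[
\bigl|P_{p_c}(\mathcal E\mid0\lr V\off D)-P_\infty(\mathcal E)\bigr|\le\eta
\]
for all non-empty $V\subseteq\partial B(R)$ and all $D$ disjoint from $B(R)$. Under
$P_p$ the conditioning event has probability at least $p^{dR}$. Requiring the
connection to stay in a larger box $B(R')$ changes this event by a set of
probability at most $\pi_{R'}$. Taking $R'$ large, we see that the displayed bound
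holds with $P_p$ and $2\eta$ in place of $P_{p_c}$ and $\eta$, for all $p\le p_c$
close to $p_c$, uniformly in $V$ and $D$.

Now suppose that $S\cup\{z\}$ is disjoint from $B(R)$. Let $D_0=C^{S\cup B(R)}(z)$,
and let $V$ be the set of vertices of $B(R)$ joined to $D_0$ by an open edge. The
value of $(D_0,V)$ is determined by the edges touching $D_0$. Moreover
$0\lr z\off S$ if and only if $0\lr V\off S\cup D_0$. Conditioning on $(D_0,V)$
proves equation \eqref{eq-step1}.

\smallskip\noindent\emph{Step 2.} We show that
\begin{equation}
\tau_p^A(0,z)=(W(A)+o(1))\,\tau_p(z).
\label{eq-step2}
\end{equation}
Let $\mathcal E_n=\{0\lr\partial B(n)\off A\}$, with $r<n<|z|$. Suppose that
$\mathcal E_n$ occurs and that $0\lr z$, but not off $A$. The part of an open path from
$0$ to $z$ which follows its last visit to $A$ then avoids $C^A(0)$. By the BK
inequality,
\[
0\le P_p(\mathcal E_n,\ 0\lr z)-\tau_p^A(0,z)\le\pi_n\sum_{u\in A}\tau_p(z-u)
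\le |B(r)|\,p^{-dr}\,\pi_n\,\tau_p(z).
\]
Apply step 1 with $S=\emptyset$ and let $n\to\infty$. Since
$P_\infty(\mathcal E_n)\to W(A)$, equation \eqref{eq-step2} follows.

\smallskip\noindent\emph{Step 3.} Translate by $-z$ and put $S=A-z$. The expectation
in the lemma becomes
\[
E_p\bigl[\one\{0\lr-z\off S\}\,F\bigl((C^S(0)-e)\cap B(r)\bigr)\bigr].
\]
Take $r+1<m<n$, with $|z|$ so large that $S\cup\{-z\}$ misses $B(n)$. Let
$C_{[n]}\subseteq C^S(0)$ be the cluster of the origin inside $B(n)$. Suppose that
there is a self-avoiding open path from $0$ to $-z$ off $S$, and that some
$u\in B(r+1)$ lies in $C^S(0)\setminus C_{[n]}$. Follow an open path from $u$ until it
first meets the former path, at $u'$ say. Either the path from $u$ leaves $B(m)$, or
else $u'\in B(m)$ and the path from $0$ leaves $B(n)$ before reaching $u'$. By the BK
inequality, this has probability at most
\[
\bigl(|B(r+1)|\,\pi_{m-r-1}+|B(m)|\,p^{-dm}\,\pi_n\bigr)\,\tau_p(z).
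\]
Up to this error we may replace $C^S(0)$ by $C_{[n]}$ in the argument of $F$. By steps
1 and 2 the resulting expectation is
$\bigl(W(A)\,E_\infty F((C_{[n]}-e)\cap B(r))+o(1)\bigr)\tau_p(z)$. Let $n\to\infty$, and
then $m\to\infty$.
\end{proof}

\section{The subcritical region}
\label{sec-sub}

\begin{proof}[Proof of proposition \ref{prop-sub}]
Fix $r$ so large that $\lambda'=\lambda\rho_r/\rho<1$. For $A\subseteq B(r)$ let
$\Theta(A)=P^I_{p,\sigma}(0\lr\infty\off A)$. Then $\Theta(A)\le\theta$, where
$\theta=\Theta(\emptyset)=\theta^I(p,\sigma)$. We may assume that $\theta>0$.

Repeat the argument for equation \eqref{eq-crude}, taking for $U$ the $\omega$-cluster
$C^A(0)$. It is contained in $B(L)$ except with probability at most $\pi_L$. The path
from $z+e$ avoids $U$, so in particular it avoids $U\cap B_{z+e}(r)$. Hence
\[
\Theta(A)\le\pi_L+t\sum_{z\in\LL_0\cap B(L)}\sum_e
E_p\Bigl[\one\{z\in C^A(0)\}\,\Theta\bigl((C^A(0)-z-e)\cap B(r)\bigr)\Bigr].
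\]
Let $p\to p_c$ and $L\to\infty$. Then $G_L(p)\to\infty$, so any bounded set of $z$
contributes a vanishing fraction of $G_L(p)$. Lemma \ref{lem-ends} with
$F=\Theta/\theta$ gives
\begin{equation}
\Theta(A)\le\pi_L+\frac\lambda\rho\,W(A)\,\overline\Theta+o(1)\,\theta,
\qquad\text{where}\quad
\overline\Theta=\frac1{2s}\sum_eE_\infty\Theta(\Xi_r^e).
\label{eq-selfcons}
\end{equation}
Put $A=\Xi_r^e$ and average over $P_\infty$ and $e$. This gives
$(1-\lambda')\overline\Theta\le\pi_L+o(1)\theta$. Substituting in equation
\eqref{eq-selfcons} with $A=\emptyset$, we obtain
\[
(1-o(1))\,\theta\;\le\;\Bigl(1+\frac{1}{\rho(1-\lambda')}\Bigr)\pi_L .\qedhere
\]
\end{proof}

\section{The surface supercritical region}
\label{sec-super}

In this section we prove proposition \ref{prop-super}. We follow a population of
\emph{seeds} in $\LL_0$. The children of a seed are the far endpoints of the
$\zeta$-open edges which leave its bulk cluster. A seed is given a weight, which
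measures how much it is obstructed by the vertices already explored near it. By lemma
\ref{lem-ends}, the total weight is multiplied on average by about $\lambda$ in each
generation.

The number of children of a seed has second moment $O(\xi^2)$. A population of
about $\xi^{9/4}$ seeds therefore obeys a law of large numbers. It explores about
$\xi^{17/4}$ vertices. Since $d-2>17/4$, these are too few to obstruct connections of
length $\xi$. Such a population can thus be moved around $\LL_0$ and regrown, which
allows a comparison with oriented percolation. The general scheme of a branching
approximation followed by a block argument is familiar from spread-out models
\cite{BDS,Pe}.

Fix $\lambda>1$, and let $t=\lambda/(2s\rho\,G(p))$. Choose $\eta\in(0,\frac16)$ with
\[
\lambda_0:=\lambda(1-\eta)(1-6\eta)>1 .
\]
All assertions in this section are for $p<p_c$ sufficiently close to $p_c$.

\subsection{The mean offspring kernel}

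For constants $M\ge1$ and $b\in(0,1)$, let $L=\lceil M\xi\rceil$ and $\ell=\xi^b$. For
$x,y\in\LL_0$ define
\[
J(x)=\rho\,t\sum_e\tau_p(x-e)\,\one\{\ell\le|x|\le5L\},\qquad
Jf(y)=\sum_{x\in\LL_0}J(x-y)f(x).
\]
Note that $\sum_xJ(x)\le\lambda$. Let $\psi(\alpha)=\cos(\pi\alpha/2)\one\{|\alpha|\le1\}$.
For $a\in\LL_0$, define the cube $Q_a=\LL_0\cap B_a(L)$ and the function
$f_a(x)=\prod_{i=1}^s\psi((x_i-a_i)/L)$ on $\LL_0$, which vanishes outside $Q_a$.

\begin{lemma}
\label{lem-kernel}
The constants $M$ and $b$ can be chosen so that the following hold, with implied
constants depending on $d$, $\lambda$ and $M$.
\begin{itemize}
\item[(a)] $Jf_a\ge\lambda(1-\eta)f_a$.
\item[(b)] If $a'=a+3Le_i$ with $i\le s$, then $Jf_{a'}\gtrsim1/\log\xi$ on $Q_a$.
\item[(c)] If $h\ge\ell$, $\alpha\in\{d-2,d-4\}$, $y\in\LL_0$ and $u\in\Z^d$, then
\[
\sum_{x\in\LL_0:\,|x-y|\ge h}J(x-y)\,(1+|x-u|)^{-\alpha}\;\lesssim\;(h+|y-u|)^{-\alpha}.
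\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $\psi\ge0$, and $\psi(\alpha)\ge\cos(\pi\alpha/2)$ for $|\alpha|\le2$, we have
\[
\psi(\alpha+\alpha')+\psi(\alpha-\alpha')\ge2\psi(\alpha)\psi(\alpha')
\qquad\text{for all }\alpha,\alpha'\in\R .
\]
The kernel $J$ is even in each coordinate. Averaging over the signs of the coordinates
gives $Jf_a\ge f_a\sum_xJ(x)f_0(x)$. Now $1-f_0(x)\lesssim|x|/L$. By (H2) and equation
\eqref{eq-G},
\[
\lambda-\sum_xJ(x)f_0(x)\lesssim
t\sum_{z\in\LL_0}\tau_p(z)\Bigl(\one\{|z|\le\ell+1\}+\frac{1+|z|}L\Bigr)
\lesssim\lambda\Bigl(b+\frac1M\Bigr)+o(1),
\]
where the implied constants depend only on $d$. Take $b$ small and $M$ large.

(b) For $y\in Q_a$ and $x\in Q_{a'}$ we have $L\le|x-y|\le5L$. By (H2) and equation
\eqref{eq-G}, $Jf_{a'}(y)\gtrsim tL^{s+2-d}\gtrsim1/\log\xi$.

(c) Let $R=h+|y-u|$. The terms with $|x-u|\ge R/4$ contribute at most
$\lambda(R/4)^{-\alpha}$. In the other terms, $2|x-y|\ge h+|y-u|-|x-u|\ge3R/4$. Hence
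$J(x-y)\lesssim tR^{2-d}$, and these terms vanish unless $R\le14L$. Their sum is
therefore at most a constant times
\[
tR^{2-d}\,R^{d-2-\alpha}\sum_{x\in\LL_0:\,|x-u|\le14L}g(x-u)
\;\lesssim\; t\,G(p)\,R^{-\alpha}\;\lesssim\;R^{-\alpha}.\qedhere
\]
\end{proof}

Fix $M$ and $b$. For the rest of this section, constants implied by $\lesssim$ may
depend on $d$, $\lambda$, $\eta$, $M$ and $b$. They do not depend on the three further
constants $\gamma$, $n$ and $r$ introduced below, although those implied by $O(\cdot)$
may. By (H2),
\begin{equation}
\tau_p(x-e)\asymp g(x)\quad\text{and}\quad J(x)\asymp t\,g(x)
\qquad\text{for }x\in\LL_0,\ \ell\le|x|\le5L .
\label{eq-Jg}
\end{equation}

\subsection{One generation}
\label{sec-gen}

Let $\gamma>0$, and let $n\ge12$ and $r\ge1$ be integers. They will be chosen in lemma
\ref{lem-gen}, independently of $p$. Put
\[
w_0=\eta\rho,\qquad N=\lceil\xi^{9/4}\rceil,\qquad
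\beta=(\log\xi)^{-1/4},\qquad \Lambda=\exp\sqrt{\log\xi}.
\]
Then $t\lesssim\beta^4$. The quantity $\Lambda$ grows faster than any power of
$\log\xi$ and slower than any positive power of $\xi$.

We build the configuration in stages. At each stage there is a finite set $S$ of
\emph{explored} vertices, and states have been assigned to exactly those edges which
touch $S$. There is also a finite set $Y\subseteq\LL_0$ of seeds. The \emph{weight} of
$y\in Y$ is $w(y)=W((S-y)\cap B(r))$. The pair $(S,Y)$ is \emph{regular} if every
$y\in Y$ satisfies
\begin{equation}
w(y)\ge w_0,\qquad
\sum_{u\in S\setminus B_y(r)}g(u-y)\le3\gamma,\qquad
\sum_{y'\in Y\setminus\{y\}}g_2(y'-y)\le2\beta .
\label{eq-reg}
\end{equation}
It is \emph{strongly regular} if this holds with $2\gamma$ in place of $3\gamma$. The
crowding near a vertex $x$ is measured by
\[
\Phi_m(x)=\sum_{u\in S}(m+|u-x|)^{2-d}+\sum_{y\in Y}(m+|y-x|)^{4-d},\qquad m\ge1 .
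\]

A \emph{generation} with target $Q\subseteq\LL_0$ and tolerance $v>0$ turns $(S,Y)$
into a new pair $(S',Y')$, as follows. List the seeds as $y_1,y_2,\dots$, and take new
independent copies $(\omega_i,\zeta_i)$ of $(\omega,\zeta)$. Consider three clusters
$C_i\subseteq\widetilde C_i\subseteq\overline C_i$ of $y_i$ in $\omega_i$:
\begin{itemize}
\item $\overline C_i$ is the cluster off $S\cap B_{y_i}(r)$;
\item $\widetilde C_i$ is the cluster inside $B_{y_i}(nL)$ and off $S$;
\item $C_i$ is the cluster inside $B_{y_i}(nL)$ and off $S\cup C_1\cup\dots\cup C_{i-1}$.
\end{itemize}
Explore $C_1,C_2,\dots$ in this order, one vertex at a time. When a vertex of $C_i$ is
explored, each unassigned edge at that vertex receives its state in
$(\omega_i,\zeta_i)$. Put $S'=S\cup\bigcup_iC_i$.

Each assigned state is copied from a variable which has not been inspected before. The
remaining variables of the copies are inspected only after this exploration, in order
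to select $Y'$, and are then discarded. Suppose that generations are run one after
another, with all choices and interruptions depending only on what has been inspected,
and that edges which are never reached are sampled independently. The resulting
configuration then has law $P^I_{p,\sigma}$.

It remains to define $Y'$. A \emph{candidate} of $y_i$ is a pair $(x,e)$ with $x\in Q$
and $\ell\le|x-y_i|\le5L$, such that $z=x-e$ lies in $\overline C_i$, $x$ does not, and
the edge from $z$ to $x$ is $\zeta_i$-open. Let $\mathcal K_i$ be the set of these
candidates. Distinct elements of $\mathcal K_i$ use distinct edges. For such a pair put
$\overline w=W((\overline C_i-x)\cap B(r))$. The candidate is \emph{good} if
\[
\overline w\ge w_0,\qquad z\in\widetilde C_i,\qquad
\sum_{u\in\overline C_i\setminus B_x(r)}g(u-x)\le\gamma .
\]
These conditions involve no other copy. The candidate is \emph{spoiled} if at least one
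of the following holds:
\begin{itemize}
\item[(i)] $z\in\widetilde C_i\setminus C_i$;
\item[(ii)] $\displaystyle\sum_{(x',e')\in\mathcal K_i\setminus\{(x,e)\}}g_2(x'-x)>\beta$;
\item[(iii)] $\displaystyle\sum_{u\in\overline C_i}(\ell+|u-x|)^{2-d}
+\sum_{(x',e')\in\mathcal K_i}(\ell+|x'-x|)^{4-d}>\Lambda^3v$;
\item[(iv)] $\displaystyle\sum_{u\in S}g(u-x)+\sum_{j\ne i}
\Bigl[\sum_{u\in\overline C_j}g(u-x)+\sum_{(x',e')\in\mathcal K_j}g_2(x'-x)\Bigr]>\Lambda^3v$.
\end{itemize}
Let $Y'$ consist of the vertices $x$ of all candidates which are good and not spoiled.
We write $w'$ and $\Phi'_m$ for the quantities associated with $(S',Y')$.

\begin{lemma}
\label{lem-gen}
The constants $\gamma$, $n$ and $r$ can be chosen so that the following hold, uniformly
in $(S,Y)$, $Q$ and $v\in[\ell^{-1/2},\ell^{-1/4}]$.
\begin{itemize}
\item[(a)] The pair $(S',Y')$ is strongly regular, and $J\Phi_1'\le\Lambda^4v$ on $Y'$.
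Every vertex of $Y'$ is joined to $Y$ by an open path.
\item[(b)] $E|Y'|\lesssim|Y|$ and $E|S'\setminus S|\lesssim\xi^2|Y|$.
\item[(c)] Suppose that $(S,Y)$ is regular, that $|Y|\le N\Lambda$, and that
\begin{equation}
\sum_{x\in Q}J(x-y)\,\Phi_1(x)\le v\qquad\text{for all }y\in Y.
\label{eq-crowd}
\end{equation}
Let $f:\LL_0\to[0,1]$ vanish outside $Q$, and suppose that
$\mu:=\sum_{y\in Y}w(y)Jf(y)\ge N/\Lambda$. Then with probability $1-O(\beta)$,
\[
\sum_{x\in Y'}w'(x)f(x)\;\ge\;(1-6\eta)\,\mu .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $p$ close to $p_c$ we have $\Lambda^3v<\min\{(1+r)^{2-d},\gamma,\beta\}$ and
$\beta<1$. Consider a good, unspoiled candidate $(x,e)$ of $y_i$. Since (iv) fails, the
set $S\cup\bigcup_{j\ne i}\overline C_j$ misses $B_x(r)$. Hence
$S'\cap B_x(r)\subseteq\overline C_i$, and so
\begin{equation}
w'(x)\ge\overline w\ge w_0 .
\label{eq-wprime}
\end{equation}
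Since (ii) and (iv) fail, no other candidate of any seed has the same vertex $x$.
The second and third sums in equation \eqref{eq-reg}, for the new pair, are at most
$\gamma+\Lambda^3v\le2\gamma$ and $\beta+\Lambda^3v\le2\beta$. Since (iii) and (iv)
fail, $\Phi'_\ell(x)\le2\Lambda^3v$. Lemma \ref{lem-kernel}(c) with $h=\ell$ gives
$J\Phi_1'(x)\lesssim\Phi'_\ell(x)$, so $J\Phi'_1(x)\le\Lambda^4v$. Finally $z\in C_i$,
because (i) fails, and $x\notin S'$. The edge from $z$ to $x$ and the edges within $C_i$
therefore received their states from the $i$th copy. Thus $x$ is joined to $y_i$.

\smallskip
(b) We have $E|C_i|\le\chi(p)\lesssim\xi^2$. A given pair $(x,e)$ belongs to
$\mathcal K_i$ with probability at most $J(x-y_i)/\rho$, so $E|\mathcal K_i|\lesssim1$.

\smallskip
(c) Fix a seed $y=y_i$ and a pair $(x,e)$ with $x\in Q$ and $\ell\le|x-y|\le5L$. Put
$z=x-e$. We begin with two bounds, valid for $1\le m\le\ell$:
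\begin{align}
E\Bigl[\one\{z\in\overline C_i\}\sum_{u\in\overline C_i}(m+|u-x|)^{2-d}\Bigr]
&\lesssim g(z-y)/m,\label{eq-own1}\\
E\Bigl[\one\{(x,e)\in\mathcal K_i\}
\sum_{(x',e')\in\mathcal K_i\setminus\{(x,e)\}}(m+|x'-x|)^{4-d}\Bigr]
&\lesssim J(x-y)\,(t/m)^{1/2}.\label{eq-own2}
\end{align}
The first follows from equations \eqref{eq-tree} and \eqref{eq-conv}, since
$m^{6-d}\le1/m$. By equations \eqref{eq-tree} and \eqref{eq-Jg}, the left side of the
second is at most a constant times
\[
J(x-y)\;t\sum_{x'\in\LL_0:\,|x'-x|\le10L}
[\,g_2(x'-y)+g_2(x'-z)\,]\,(m+|x'-x|)^{4-d}.
\]
If $s=d-2$, the sum is $\lesssim m^{6-d}$ by equation \eqref{eq-conv}, which suffices.
If $s=d-1$, then $t\lesssim1/L$, so $t\lesssim t^{1/2}(m+|x'-x|)^{-1/2}$ in every term.
Equation \eqref{eq-conv} then bounds $t$ times the sum by a constant times
$t^{1/2}m^{13/2-d}$. This proves equation \eqref{eq-own2}.

\smallskip\noindent\emph{The good candidates.}
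Let $X_i$ be the sum of $\overline wf(x)$ over the good candidates of $y_i$. Apply lemma
\ref{lem-ends} with $A=(S-y)\cap B(r)$ and $F=W\one\{W\ge w_0\}\ge W-w_0$. Since
$\rho_r\ge\rho$, $w(y)\ge w_0$ and $|z-y|\ge\ell-1\to\infty$, it gives
\begin{equation}
E\bigl[\overline w\,\one\{z\in\overline C_i,\ \overline w\ge w_0\}\bigr]
\;\ge\;(1-2\eta)\,\rho\,w(y)\,\tau_p(z-y).
\label{eq-main}
\end{equation}
Note that $\overline w\ge w_0$ forces $x\notin\overline C_i$.

If $z\in\overline C_i\setminus\widetilde C_i$, then a self-avoiding $\omega_i$-open path
from $y$ to $z$ either visits $S\setminus B_y(r)$ or reaches the boundary of $B_y(nL)$.
We use the BK inequality in both cases. In the first we apply equations \eqref{eq-gg}
and \eqref{eq-reg}. In the second we cut the path at its first boundary vertex, which
is at distance at least $nL/2$ from $z$, and apply the second bound in (H3). The
result is
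\begin{equation}
P\bigl(z\in\overline C_i\setminus\widetilde C_i\bigr)
\lesssim g(z-y)\,\bigl[\gamma+\Phi_1(x)+n^{2-d}\bigr].
\label{eq-loss1}
\end{equation}
By equation \eqref{eq-own1} with $m=r$ and Markov's inequality,
\begin{equation}
P\Bigl(z\in\overline C_i,\ \sum_{u\in\overline C_i\setminus B_x(r)}g(u-x)>\gamma\Bigr)
\lesssim\frac{g(z-y)}{\gamma r}.
\label{eq-loss2}
\end{equation}
Recall that $g(z-y)\lesssim\tau_p(z-y)$. We now choose $\gamma$ small, and then $n$ and $r$
large, so that the bounds \eqref{eq-loss1} and \eqref{eq-loss2}, apart from the term
containing $\Phi_1(x)$, add up to at most $\eta\rho w_0\tau_p(z-y)$.

Subtract these two probabilities from equation \eqref{eq-main}, multiply by $tf(x)$, and
sum over $(x,e)$. By equation \eqref{eq-crowd},
\[
EX_i\ge(1-3\eta)\,w(y)Jf(y)-O(v).
\]
Since $v|Y|\le v\Lambda^2\mu=o(\mu)$, it follows that $\sum_iEX_i\ge(1-4\eta)\mu$. The
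first inequality in equation \eqref{eq-tree}, together with equation \eqref{eq-G}, gives
\[
EX_i^2\le E|\mathcal K_i|^2\lesssim
1+t^2\sum_{u\in\Z^d}\tau_p(u-y)\Bigl(\sum_{z'\in\LL_0}\tau_p(z'-u)\Bigr)^2\lesssim\xi^2 .
\]
The $X_i$ are independent. By Chebyshev's inequality,
\begin{equation}
P\Bigl(\sum_iX_i<(1-5\eta)\mu\Bigr)\lesssim\frac{\xi^2|Y|}{\mu^2}
\le\frac{\xi^2\Lambda^3}{N}\le\beta .
\label{eq-cheb}
\end{equation}

\smallskip\noindent\emph{The spoiled candidates.}
We bound the probability that $(x,e)$ is a candidate of $y_i$ and is spoiled.

If (i) holds, then a self-avoiding $\omega_i$-open path from $y$ to $z$ visits
$\overline C_j$ for some $j\ne i$. By independence, the BK inequality and equations
\eqref{eq-gg} and \eqref{eq-reg}, the probability is at most
\[
t\sum_{j\ne i}\sum_u\tau_p(u-y_j)\,\tau_p(u-y)\,\tau_p(z-u)
\;\lesssim\;J(x-y)\,[\,\beta+\Phi_1(x)\,].
\]
For the other three conditions we use Markov's inequality. Equation \eqref{eq-own2} with
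$m=1$ bounds the probability for (ii) by a constant times $J(x-y)t^{1/2}/\beta$, and
$t^{1/2}/\beta\lesssim\beta$. Equations \eqref{eq-own1} and \eqref{eq-own2} with $m=\ell$
bound the probability for (iii) by a constant times
$J(x-y)\ell^{-1/2}/(\Lambda^3v)\le J(x-y)\Lambda^{-3}$. (The candidate itself contributes
only $\ell^{4-d}$ to the sum in (iii).) The sum in (iv) is independent of the $i$th copy.
Its mean is $\lesssim\Phi_1(x)$, by $g*g\lesssim g_2$ and lemma \ref{lem-kernel}(c).
Altogether,
\[
P\bigl((x,e)\text{ is a spoiled candidate of }y_i\bigr)
\lesssim J(x-y)\Bigl[\beta+\frac{\Phi_1(x)}{\Lambda^3v}\Bigr].
\]
Let $X^*$ be the sum of $f(x)$ over the spoiled candidates of all seeds. By equation
\eqref{eq-crowd},
\[
EX^*\lesssim\beta\sum_{y\in Y}Jf(y)+\frac{|Y|}{\Lambda^3}
\le\frac{\beta\mu}{w_0}+\frac{\mu}{\Lambda}\lesssim\beta\mu .
\]
Thus $X^*\le\eta\mu$ with probability $1-O(\beta)$. By equation \eqref{eq-wprime}, and
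because the retained candidates have distinct vertices,
$\sum_{x\in Y'}w'(x)f(x)\ge\sum_iX_i-X^*$. Part (c) now follows from equation
\eqref{eq-cheb}.
\end{proof}

\subsection{Proof of proposition \ref{prop-super}}

Call the points $3nL(ie_1+je_2)$, for integers $i,j\ge0$, \emph{sites}. A site $a$ becomes
\emph{occupied} when it is given a set $Y_a\subseteq Q_a$ of $N$ seeds such that $(S,Y_a)$
is strongly regular at that moment.

Start with $S=\emptyset$. Let $Y_0$ consist of $N$ points of $Q_0$ taken from a grid of mesh
$\lfloor LN^{-1/s}\rfloor$. Since $d-4<s$, the third sum in equation \eqref{eq-reg} is
$\lesssim NL^{4-d}=o(\beta)$. So the origin is occupied.

We process the occupied sites one at a time, in order of increasing $i+j$. Let
\[
T=\lceil(n+1)\log\log\xi/\log\lambda_0\rceil .
\]
To process $a$, let $I$ be the set of $i\in\{1,2\}$ for which $a+3nLe_i$ is not yet occupied.
Starting from the current $S$ and the seeds $Y_a$, run $n+T$ generations. Generation $j$ has
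tolerance $v_j=\ell^{-1/2}\Lambda^{4(j-1)}$ and target
\[
\bigcup_{i\in I}Q_{a(i,j)},\qquad\text{where}\quad a(i,j)=a+3L\min\{j,n\}\,e_i .
\]
Thus the population moves for $n$ generations, and then grows in place for $T$ generations.
Since $\Lambda^{4(n+T)}=\xi^{o(1)}$, every $v_j$ lies in $[\ell^{-1/2},\ell^{-1/4}]$.

We abort the procedure, in the middle of a generation if necessary, when it is about to
explore more than $\xi^{13/3}$ vertices in all. The site $a$ \emph{succeeds} if the procedure
is not aborted and, for each $i\in I$, the cube at $a+3nLe_i$ contains at least $N$ of the
final seeds. In that case each of these sites is given $N$ of the seeds in its cube, and it
becomes occupied by lemma \ref{lem-gen}(a). All other seeds produced by the procedure are
discarded.

\smallskip\noindent\emph{Claim:} Conditionally on the past, a processed site succeeds with
probability $1-o(1)$, uniformly in the past.

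\smallskip\noindent\emph{Proof of claim:} Each processed site adds at most $\xi^{13/3}$
vertices to $S$, all within distance $5nL$ of that site. The sites form a two-dimensional
array and $d\ge7$. Hence at all times, and for all $y$,
\begin{equation}
\sum_{u\in S}(L+|u-y|)^{2-d}=O\bigl(\xi^{13/3}L^{2-d}\bigr)=O(\xi^{-2/3}).
\label{eq-past}
\end{equation}

Consider the procedures run after $a$ became occupied and before its own turn. None of them
starts at $a$ or is directed at $a$. Their seeds therefore lie within distance $L$ of segments
which are at distance at least $3nL$ from $a$. So the vertices they explore are at distance at
least $(2n-2)L\ge L$ from $Q_a$. They do not change the weights of the seeds in $Y_a$. By
equation \eqref{eq-past} they add $O(\xi^{-2/3})$ to the second sum in equation
\eqref{eq-reg}. Thus $(S,Y_a)$ is regular when the turn of $a$ comes.

The target of the first generation is at distance at least $L$ from $Y_a$. By lemma
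\ref{lem-kernel}(c) with $h=L$, the left side of equation \eqref{eq-crowd} is at most a
constant times
\[
\Phi_L(y)\le O(\xi^{-2/3})+NL^{4-d}=O(\xi^{-2/3}).
\]
Since $v_1\ge\xi^{-1/2}$, equation \eqref{eq-crowd} holds in the first generation. In every
later generation, regularity and equation \eqref{eq-crowd} are supplied by lemma
\ref{lem-gen}(a).

By lemma \ref{lem-gen}(b) and Markov's inequality, a generation satisfies $|Y'|\le|Y|/\beta$
and $|S'\setminus S|\le\xi^2|Y|/\beta$ with conditional probability $1-O(\beta)$. As long as
these bounds hold, the number of seeds is at most $N\beta^{-(n+T)}\le N\Lambda$. The number
of vertices explored is then at most $\xi^{17/4+o(1)}$, so the procedure is not aborted.

Fix $i\in I$. Let $Z_j$ be the sum of $w(y)f_{a(i,j)}(y)$ over the seeds produced by generation
$j$, with their weights at that time, and put $Z_0=Nw_0$. Apply lemma \ref{lem-gen}(c) to
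generation $j$ with $f=f_{a(i,j)}$. By lemma \ref{lem-kernel}, we have
$\mu\gtrsim Z_{j-1}/\log\xi$ if $j\le n$, and $\mu\ge\lambda(1-\eta)Z_{j-1}$ if $j>n$. By
induction on $j$, outside an event of total probability $O((n+T)\beta)=o(1)$, the hypothesis
$\mu\ge N/\Lambda$ holds at every step, and
\[
Z_n\ge N(\log\xi)^{-n-1},\qquad Z_{n+T}\ge\lambda_0^TZ_n\ge N .
\]
Each seed contributes at most $1$ to $Z_{n+T}$, and only if it lies in the cube at $a+3nLe_i$.
This proves the claim.

\smallskip
When a site succeeds, both of its forward neighbours are occupied. By the claim and the usual
sequential coupling (as in reference \cite{GM}), the set of occupied sites dominates the
cluster at the origin in independent oriented site percolation on $\Z^2$ with density $1-o(1)$.
For $p$ close to $p_c$ it is therefore infinite with positive probability. By lemma
\ref{lem-gen}(a), all seeds are joined to the finite set $Y_0\subseteq\LL_0$. So some vertex of
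$Y_0$ lies in an infinite cluster with positive probability. Translation invariance along
$\LL_0$ gives $\theta^I(p,\sigma)>0$. \qed

\section{The percolation probability with a critical bulk}
\label{sec-theta}

\begin{theorem}
\label{thm-theta}
Let $d\ge11$, or more generally let $d>6$ and assume \emph{(H1)}. As $\eps\downarrow0$,
\[
\theta^I(p_c,p_c+\eps)\asymp\eps^2\quad\text{if }s=d-1,\qquad
\theta^I(p_c,p_c+\eps)=\exp\Bigl(-\frac{K_2+o(1)}{\eps}\Bigr)\quad\text{if }s=d-2 .
\]
\end{theorem}

\begin{proof}
Fix $\eta\in(0,K_2)$. For the upper bounds we apply proposition \ref{prop-sub} at $p=p_c$.
Here $t=\eps/(1-p_c)$, and the condition on $t$ reads $\eps\,G_L(p_c)\le\lambda d\Gamma/s$. If
$s=d-1$, then $G_L(p_c)\lesssim L$, and we may take $L$ of order $1/\eps$. If $s=d-2$, then
$G_L(p_c)\sim2d\Gamma(\log L)/(sK_2)$ by equations \eqref{eq-const} and \eqref{eq-GL}. We may then
take $L=\lfloor\exp((K_2-\eta)/(2\eps))\rfloor$, with $\lambda$ close to $1$. In both cases the
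bound $\pi_L\lesssim L^{-2}$ gives the result.

For the lower bounds, let $\delta=\eps^2/(4K_1^2)$ if $s=d-1$, and
$\delta=\exp(-(K_2+\eta)/\eps)$ if $s=d-2$. By theorem \ref{thm-curve},
$\sigma^*(p_c-2\delta)<p_c+\eps-\delta$ for small $\eps$. Consider the segment
\[
(p,\sigma)=(p_c-2\delta+\alpha,\ p_c+\eps-\delta+\alpha),\qquad0\le\alpha\le\delta .
\]
On it we have $\theta^I>0$, $t\lesssim\eps$ and $G(p)\lesssim1/\eps$. By equations
\eqref{eq-crude} and \eqref{eq-G}, $P^I_{p,\sigma}(y\lr\infty)\lesssim\theta^I(p,\sigma)$ for
every $y\in\Z^d$.

We now use the argument of Duminil-Copin and Tassion \cite{DT}. For a finite set $U\ni0$, let
$\varphi(U)$ be the sum of $P^I_{p,\sigma}(0\lr x\text{ in }U)$ over all pairs of neighbours
$x\in U$, $y\notin U$. The BK inequality gives
$\theta^I\le\varphi(U)\sup_yP^I_{p,\sigma}(y\lr\infty)$. Hence $\varphi(U)\ge c$ on the segment,
for a constant $c>0$ independent of $U$ and $\eps$.

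Let $q(\alpha)=P^I_{p,\sigma}(0\lr\partial B(m))$, and let $\mathcal U$ be the set of vertices of
$B(m)$ which are not joined to $\partial B(m)$. Given $\mathcal U$, the edges inside $\mathcal U$
have their original law. If $0\in\mathcal U$, then an edge from $x\in\mathcal U$ to
$y\notin\mathcal U$ is pivotal whenever $0\lr x$ in $\mathcal U$. By Russo's formula,
\[
q'(\alpha)\ge E\bigl[\varphi(\mathcal U)\one\{0\in\mathcal U\}\bigr]\ge c\,(1-q(\alpha)).
\]
Integrate and let $m\to\infty$. This gives
$\theta^I(p_c,p_c+\eps)\ge\theta^I(p_c-\delta,p_c+\eps)\ge1-\exp(-c\delta)$. Since $\eta$ was
arbitrary, the proof is complete.
\end{proof}

\section{Conclusions}
\label{sec-conc}

For $d\ge11$ we have shown that a critical bulk tolerates a weak enhancement on a defect plane
exactly when the codimension is at least three. In codimensions one and two, the critical curve
ends at $(p_c,p_c)$ with a vertical tangent, and its jump there has size exactly $p_c$. The
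surface transition occurs when $2s\rho\,t\,G(p)$ is asymptotically $1$. The avoidance constant
$\rho$ also fixes the amplitude of the bulk susceptibility, and this is why the final formulae
contain only $\xi_0$. Eliminating $\xi_0$ from equation \eqref{eq-const} gives the relation
\[
\frac{K_2}{K_1^2}=\frac{\pi(d-1)^2}{d(d-2)}
\]
between the critical curves of the two defects.

For $7\le d\le10$ our results are conditional on (H1), and we prove nothing for $d\le6$. The
case $(d,s)=(3,2)$ is of particular interest. The numerical value of $\nu$ in three dimensions is
about $0.88$, so the scaling heuristic suggests that $\sigma^*(p_c)=p_c$ there too, with
$\sigma^*(p)-p_c$ of order $(p_c-p)^{1-\nu}$. So small an exponent would be hard to see in
simulations. The estimate $\sigma^*(p_c)\approx0.294$ of reference \cite{IJM}, which exceeds
$p_c(3)\approx0.249$, would then be a finite-size effect. This remains a conjecture.

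\appendix

\section{Asymptotics for the homogeneous model}

We prove proposition \ref{prop-bulk}. Sharper asymptotics for $\chi$ and $\tau_p$ are known for
$d\ge15$ by the lace expansion \cite{LS}, and a formula for the susceptibility amplitude of the
Ising model, analogous to ours for $\Gamma$, is given in reference \cite{Pa}. We include a proof
because we need the identity relating $\Gamma$ to $\rho$, under our assumptions. In this appendix,
sums over $e$ run over all $2d$ unit vectors.

\subsection{The susceptibility}

For $p<p_c$, Russo's formula gives (see reference \cite{AN})
\begin{equation}
(1-p)\,\partial_p\tau_p(x)=\sum_{z\in\Z^d}\sum_eE_p\bigl[\one\{z\in C\}\,\tau_p^{C}(z+e,x)\bigr].
\label{eq-russo}
\end{equation}
The exponential decay of the cluster size justifies its use in infinite volume, as well as the
termwise differentiation below. The right side is $\lesssim g_2(x)$, and $\tau_p(x)$ is
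left-continuous in $p$. Hence
\begin{equation}
0\le\tau_{p_c}(x)-\tau_p(x)\lesssim(p_c-p)\,g_2(x).
\label{eq-near}
\end{equation}

In equation \eqref{eq-russo}, replace the obstacle $C$ by $C\cap B_{z+e}(r)$. By the BK inequality,
this increases $\tau^C_p(z+e,x)$ by at most
$\sum_{u\in C\setminus B_{z+e}(r)}\tau_p(u-z-e)\tau_p(x-u)$. By the tree-graph inequality, the total
change in the right side, summed over $x$, is at most
\[
\chi(p)^2\sum_e\ \sum_{u:\,|u-e|>r}(\tau_p*\tau_p)(u)\,\tau_p(u-e)\;\lesssim\;\chi(p)^2/r .
\]
After the replacement, apply equation \eqref{eq-step2} to the connection from $z+e$ to $x$. Then
apply lemma \ref{lem-ends}, with $A=\emptyset$ and $F=W$, to the connection from $0$ to $z$. The
summand becomes $(\rho_r+o(1))\tau_p(z)\tau_p(x-z-e)$ as $p\uparrow p_c$ and $|z|,|x-z|\to\infty$.
The terms in which $|z|$ or $|x-z|$ is bounded contribute $O(\chi(p))$ in total. Letting
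$r\to\infty$, we obtain
\[
\sum_x\Bigl|(1-p)\,\partial_p\tau_p(x)-\rho\sum_e(\tau_p*\tau_p)(x-e)\Bigr|=o(\chi(p)^2).
\]
Therefore, uniformly in $k$,
\begin{equation}
(1-p)\,\partial_p\hat\tau_p(k)=2\rho\Bigl(\sum_{i=1}^d\cos k_i\Bigr)\hat\tau_p(k)^2+o(\chi(p)^2).
\label{eq-ode}
\end{equation}
At $k=0$ this says that $-\partial_p(1/\chi)\to2d\rho/(1-p_c)$. Since $1/\chi(p)\asymp p_c-p$, we
conclude that $\rho>0$ and that $\chi(p)\sim\Gamma/(p_c-p)$ with $\Gamma=(1-p_c)/(2d\rho)$.

\subsection{Codimension two}

Let $s=d-2$. By (H1) and the identity $(d-2)\Omega_d=2\pi\Omega_{d-2}$,
\begin{equation}
G_L(p_c)\sim K_0\,\Omega_{d-2}\log L=\frac{\Gamma}{2\pi\xi_0^2}\log L\qquad\text{as }L\to\infty .
\label{eq-GL}
\end{equation}
By (H2), the terms of $G(p)$ with $|z|>\xi$ contribute $O(1)$. By equation \eqref{eq-near},
replacing $\tau_p$ by $\tau_{p_c}$ in the other terms also changes the sum by $O(1)$. Thus
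$G(p)=G_\xi(p_c)+O(1)$, as required.

\subsection{Codimension one}

Let $s=d-1$. For $\alpha\in(0,1]$, $k\in\R^d$ and small $\delta>0$, define
\[
u_\delta(\alpha,k)=\delta\,\hat\tau_{p_c-\alpha\delta}\bigl(\sqrt\delta\,k\bigr).
\]
This is non-negative, since $\tau_p$ is positive definite \cite{AN}. We show that
\begin{equation}
\lim_{\delta\downarrow0}u_\delta(1,k)=\frac{\Gamma}{1+\xi_0^2\|k\|^2}.
\label{eq-OZ}
\end{equation}

By (H2), $u_\delta\lesssim\alpha^{-1}$ and $\|\nabla_ku_\delta\|\lesssim\alpha^{-3/2}$. By equation
\eqref{eq-ode}, $\partial_\alpha u_\delta=-u_\delta^2/\Gamma+o(1)$, locally uniformly on
$(0,1]\times\R^d$. So every sequence $\delta\to0$ has a subsequence along which $u_\delta$ converges
locally uniformly to a continuous function $u\ge0$ with $\partial_\alpha u=-u^2/\Gamma$. As
$\alpha\downarrow0$, $u(\alpha,k)$ increases to a limit $u_*(k)\in[0,\infty]$, and
\begin{equation}
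u(1,k)=\bigl(1/u_*(k)+1/\Gamma\bigr)^{-1}.
\label{eq-solve}
\end{equation}

To identify $u_*$, take a smooth, compactly supported $h\ge0$, and let
$\hat h(x)=\int h(k)\exp(ik\cdot x)\,dk$. By equation \eqref{eq-near},
\[
\int u_\delta(\alpha,k)h(k)\,dk=\delta\sum_x\tau_{p_c-\alpha\delta}(x)\,\hat h(\sqrt\delta\,x)
=\delta\sum_x\tau_{p_c}(x)\,\hat h(\sqrt\delta\,x)+O(\alpha),
\]
uniformly in $\delta$. By (H1), the first term on the right converges as $\delta\to0$ to
\[
\int K_0\|x\|^{2-d}\,\hat h(x)\,dx=\int\frac{(d-2)\Omega_dK_0}{\|k\|^2}\,h(k)\,dk .
\]
Letting $\alpha\downarrow0$ shows that $u_*(k)=\Gamma/(\xi_0^2\|k\|^2)$ for almost every $k$. Equation
\eqref{eq-solve} and the continuity of $u(1,\cdot)$ now prove equation \eqref{eq-OZ}.

Finally, the bound on $\hat\tau_p$ in (H1) gives $u_\delta(1,\kappa e_d)\lesssim\min\{1,\kappa^{-2}\}$ for
$|\kappa|\le\pi/\sqrt\delta$. By Fourier inversion in the last coordinate and dominated convergence,
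\[
\sqrt\delta\;G(p_c-\delta)=\frac1{2\pi}\int_{-\pi/\sqrt\delta}^{\pi/\sqrt\delta}u_\delta(1,\kappa e_d)\,d\kappa
\;\longrightarrow\;\frac1{2\pi}\int_{\R}\frac{\Gamma\,d\kappa}{1+\xi_0^2\kappa^2}=\frac{\Gamma}{2\xi_0}.
\]
This completes the proof of proposition \ref{prop-bulk}. \qed

\end{document}
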